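# Singular sets of pendent capillary graphs are minimal varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the capillary equation with negative gravity outside a closed set $K\subset\mathbb R^n$. Suppose either that $|u|\to\infty$ at $K$, with no hypothesis on $K$, or that $K$ lies in a $C^2$ submanifold of codimension two, with no hypothesis on $u$. We prove that the set of poles is stratified by stationary varifolds of dimensions at most $n-2$. Conversely, every minimal submanifold of codimension at least two is locally the pole set of a solution. We also prove a universal height estimate, and we answer Finn's 1976 question on bounded isolated singularities in the negative.

## 1. Introduction

The equation

$$\operatorname{div}\frac{Du}{\sqrt{1+|Du|^2}}=-u,\qquad x\in\mathbb R^n,\ n\ge2, \tag{1}$$

describes pendent drops. For the opposite sign of gravity, isolated singularities are removable [F1]. For (1), Concus and Finn [CF] found a radial solution with a pole, whose uniqueness among radial solutions was established in [CF, BV, Ni]. Finn [F2] showed that $u=o(1/|x|)$ implies boundedness, and asked whether bounded isolated singularities are removable.

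The strongest result so far is due to Deng, Li, Liu and Ma [DLLM]. They prove that every unbounded isolated singularity satisfies

$$\pm u=\frac{n-1}{|x|}-\frac{n+3}{2(n-1)^2}|x|^3+O(|x|^5), \tag{2}$$

and that bounded ones are continuous if $n\le7$. They leave Finn's question open.

All these results assume that the singularity is an isolated point. Here we describe the singular set without that assumption.

Let $\Omega\subset\mathbb R^n$ be open and connected, let $K\subsetneq\Omega$ be relatively closed, and let $u\in C^2(\Omega\setminus K)$ solve (1). Write $d=\operatorname{dist}(\cdot,K)$. We assume one of the following.

* **(A)** $|u(x)|\to\infty$ whenever $x$ tends to a point of $K$. Equivalently, the graph is properly embedded in $\Omega\times\mathbb R$. Nothing is assumed about $K$.
* **(B)** Near each of its points, $K$ lies in a $C^2$ submanifold of dimension $n-2$, or satisfies $|\{d<\rho\}|=o(\rho^2)$. Nothing is assumed about $u$.

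Let $P\subset K$ be the set of points at which $\limsup u=+\infty$. Negative poles are treated by replacing $u$ with $-u$.

**Theorem 1 (structure of the pole set).** *Assume (A) or (B). Then $\mathcal H^{n-1}(K)=0$. Put $\Omega_{n-2}=\Omega$. For $k=n-2,\dots,0$ in turn, the weak limit*

$$\mu_k=\lim_{t\to\infty}t^{\,n-k}\,\mathbf 1_{\{u>t\}}\,dx$$

*exists as a Radon measure on $\Omega_k$. Put $P_k=\operatorname{spt}\mu_k$ and $\Omega_{k-1}=\Omega_k\setminus P_k$. Then:*

1. *$P=P_{n-2}\cup\dots\cup P_0$, and $P\cap\Omega_k$ has locally finite $k$-dimensional upper Minkowski content in $\Omega_k$.*
2. *For $k\ge1$, $\mu_k$ is the weight of a stationary rectifiable $k$-varifold in $\Omega_k$ with density at least $c(n)>0$. A relatively open dense subset of $P_k$ is a smooth $k$-dimensional minimal submanifold.*
3. *$P_0$ is locally finite in $\Omega_0$.*

**Corollary 2.**

*(a) Assume (A), and that $n=2$ or $K$ is compact. Then $K$ is discrete, so (2) holds at each of its points.*

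*(b) Let $K$ be a connected $C^2$ submanifold of dimension $1\le k\le n-2$, and let $u$ be any solution in $\Omega\setminus K$. Either $K$ is minimal and $u$ is unbounded near every point of $K$, or $u$ is locally bounded off a relatively closed set of locally finite $\mathcal H^{k-1}$ measure.*

Locally, minimality is the only obstruction.

**Theorem 3 (converse).** *Let $K\subset\mathbb R^n$ be a minimal submanifold of dimension $1\le k\le n-2$. Every point of $K$ has a neighborhood $\Omega$ such that (1) has a solution in $\Omega\setminus K$ with*

$$u=\frac{n-k-1}{d}+O(1).$$

**Theorem 4 (universal estimate).** *Every solution of (1) in an open set $D\subset\mathbb R^n$ satisfies*

$$|u(x)|\le C(n)\Big(1+\frac1{\operatorname{dist}(x,\partial D)}\Big).$$

*In particular, entire solutions are bounded by a dimensional constant.*

**Theorem 5 (Finn's question).** *For every $n\ge2$ there is a function $u$, continuous near $0$ and analytic off $0$, which solves (1) off $0$ and satisfies $u(x_1,0)\sim(6nx_1)^{1/3}$. Thus bounded isolated singularities need not be classically removable.*

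**Method and related work.** High level sets of $u$ have almost constant mean curvature. Constant mean curvature tubes around minimal submanifolds were constructed in [MP, MMP]. Minimality of the core was proved in [MP] for a smooth core, under additional geometric hypotheses.

In Theorem 1 neither smoothness nor the dimension is known in advance. Our main tool is a convex test function (Lemma 7) that forces the dimension of $P$ to drop from one integer to the next. Testing a divergence-free tensor with a Monge–Ampère potential is an idea familiar from Serre [Se]. Our tensor has no sign, so we also need an upper bound on the Hessian. The tensor is the Noether stress that [DLLM] use to obtain the tail law at an isolated pole. We identify the limit varifold as in Ambrosio–Soner [AS]. The results of [DLLM] are used only for the last clause of Corollary 2(a).

We do not determine the densities of the $\mu_k$. We also do not treat arbitrary $\mathcal H^{n-1}$-null sets $K$ without a hypothesis on $u$.

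**Notation.** Put $W=\sqrt{1+|Du|^2}$, $T=Du/W$ and $\nu=1/W$. Points of $\mathbb R^{n+1}$ are written $(x,z)$, and its balls $\mathbf B_r$. Let $\Sigma$ be the graph, $E$ the subgraph, $N=(-T,\nu)$ the upward normal, and $A$ the second fundamental form. Equation (1) says $H:=\operatorname{div}_\Sigma N=z$. Hence

$$\Delta_\Sigma(x,z)=-zN,\qquad \Delta_\Sigma\nu+|A|^2\nu=1-\nu^2,\qquad (1-\nu^2)W=T\cdot Du. \tag{3}$$

Extended independently of $z$, $N$ is a unit vector field with divergence $u(x)$.

## 2. Proof of Theorem 4

**Claim.** *If $L=L(n)$ is large, no solution on $\overline B_{L/t}(x_0)$ satisfies $u(x_0)=t\ge L$ and $u\le2t$.*

The theorem follows by a doubling argument, as in [PQS]. Suppose $t_0=u(x_0)\ge L$ and $\overline B_{2L/t_0}(x_0)\subset D$. The claim gives points with $|x_{j+1}-x_j|\le L/u(x_j)$ and $u(x_{j+1})>2u(x_j)$. They stay in this compact ball, which is impossible. The same argument applies to $-u$.

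To prove the claim, suppose there is such a solution, with $x_0=0$. Put

$$f=\frac ut-\frac12-\frac{2t^2|x|^2}{L^2},\qquad q=48n .$$

Then $f\le3/2$, $f<0$ on $\partial B_{L/t}$, and $t/2<u\le 2t$ on $\{f>0\}$. By (3), $|\Delta_\Sigma f|\le Ct^2/L$ on $\{f>0\}$.

Multiply the equation for $\nu$ by $f_+^q$ and integrate over $\Sigma$. Since $|A|^2\ge u^2/n$ and $\Delta_\Sigma f_+^q\ge qf_+^{q-1}\Delta_\Sigma f$,

$$\frac{t^2}{4n}\int f_+^q\,dx\le\frac{Ct^2}L\int f_+^{q-1}dx+\int f_+^q\,T\cdot Du\,dx .$$

We have $|Du-tDf|\le4t^2/L$. By (1),

$$t\int f_+^q\,T\cdot Df=\frac t{q+1}\int uf_+^{q+1}\le\frac{3t^2}{q+1}\int f_+^q .$$

For $L\ge64n$ it follows that $\int f_+^q\le (C/L)\int f_+^{q-1}$. Hölder's inequality gives

$$\int f_+^q\,dx\le CL^{n-q}t^{-n}. \tag{4}$$

For a lower bound, let $v(r)=|E\cap\mathbf B_r(0,t)|$. The divergence theorem for $N$ gives $\mathcal H^n(\Sigma\cap\mathbf B_r)\le v'+2tv$. The isoperimetric inequality then gives $cv^{n/(n+1)}\le2v'+2tv$. For $r\le r_0=c(n)/t$ the last term is absorbed, so $v(r_0)\ge cr_0^{n+1}$.

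Thus $B_{r_0}\cap\{u>t-r_0\}$ has measure at least $ct^{-n}$, and $f\ge1/4$ on this set. This contradicts (4) for large $L$. ∎

## 3. The equation across $K$

Until the end of Section 5 we replace (A) by the following condition, which will turn out to be equivalent.

* **(A′)** $u$ extends to a continuous map $\Omega\to[-\infty,\infty]$ that is infinite on $K$.

A *step* is a smooth nondecreasing function $h$ that equals $0$ on $(-\infty,0]$ and $1$ near $+\infty$. Put $b(s)=\int_0^s\tau h'(\tau)\,d\tau$, $h_t(s)=h(s/t)$ and $b_t(s)=t\,b(s/t)$.

**Proposition 6.** *Under (A′) or (B), $|K|=0$ and $u\in L^1_{\rm loc}(\Omega)$. Moreover:*

* **(S1)** *$\Sigma$ has locally finite area in $\Omega\times\mathbb R$, and $\int_\Sigma\operatorname{div}_\Sigma Y=\int_\Sigma z\,Y\cdot N$ for all vector fields $Y\in C^1_c(\Omega\times\mathbb R)$.*
* **(S2)** *If $\beta'\in C_c^\infty(\mathbb R)$, then $D(\beta(u))=\beta'(u)Du$ in $\mathcal D'(\Omega)$.*
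* **(S3)** *There is a Radon measure $\sigma\ge0$, supported in $P$ and zero in case (B), such that for every step $h$,*
$$\operatorname{div}(h(u)T)=h'(u)\,T\cdot Du-uh(u)-\sigma\quad\text{in }\mathcal D'(\Omega).$$

Taking $Y=h'(z)(X(x),0)$ in (S1) and using (S2), we obtain

$$\int h'(u)W\big(\operatorname{div}X-DX(T,T)\big)+h''(u)\,T\cdot X\,dx=\int b(u)\operatorname{div}X\,dx \tag{5}$$

for $X\in C_c^1(\Omega;\mathbb R^n)$. If $X$ is supported off $K$, this is classical.

### Proof under (A′)

Statements (S1) and (S2) are immediate. Hence (5) holds, with $b(u)$ extended continuously to $K$. For $\lambda>1$,

$$h_\lambda'(u)\,T\cdot Du+u\,(h-h_\lambda)(u)=h'(u)\,T\cdot Du-\operatorname{div}\big((h-h_\lambda)(u)T\big),$$

and all terms vanish near $K$. Both terms on the left are nonnegative, and the right side converges in $\mathcal D'(\Omega)$ as $\lambda\to\infty$. So $u_+\mathbf 1_{\Omega\setminus K}\in L^1_{\rm loc}(\Omega)$, and $h_\lambda'(u)T\cdot Du$ converges to a measure $\sigma$ as in (S3). It is independent of $h$, because the difference of two steps has compact support.

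Now apply (5) to $h_\lambda$. The left side stays bounded. Dividing by $\lambda$ and letting $\lambda\to\infty$ gives $\int_{\{u=+\infty\}}\operatorname{div}X=0$ for all $X$. Thus $\mathbf 1_{\{u=+\infty\}}$ is a.e. constant, and it vanishes on the nonempty open set $\Omega\setminus K$. The same arguments apply to $-u$. ∎

### Proof under (B)

**Step 1: the possible defect.** We work in a small ball. In the submanifold case we enlarge $K$ to the submanifold. Theorem 4 gives $|u|\le C_0/d$. Since $|\{d<\rho\}|\le C\rho^2$, we have $u\in L^1_{\rm loc}$.

Let $I$ be a bounded interval and $\delta=d(x)$. Test (1) with $\int_{-\infty}^{u}\mathbf 1_I$ times a cutoff supported in $B_{\delta/2}(x)$. This gives

$$\int_{B_{\delta/4}(x)\cap\{u\in I\}}W\le C(|I|\delta^{n-1}+\delta^n).$$

Summing over a cover with bounded overlap, we get, for $B_r$ centered on $K$ and $\rho\le r$,

$$\int_{B_r\cap\{d<\rho,\ u\in I\}}W\le C\int_{B_{2r}\cap\{d<2\rho\}}\Big(1+\frac{|I|}d\Big). \tag{6}$$

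So the area is locally finite. Cutting off at distance $\rho$ from $K$ and letting $\rho\to0$ proves (S2), and (S3) with $\sigma=0$. It also gives

$$F(Y):=\int_\Sigma(\operatorname{div}_\Sigma Y-zY\cdot N),\qquad |F(Y)|\le\liminf_{\rho\to0}\frac C\rho\int_{\Sigma\cap\{d<\rho\}}|Y| .$$

If $|\{d<\rho\}|=o(\rho^2)$, then (6) yields $F=0$.

In the submanifold case, put $\Gamma=K\times\mathbb R$. For balls centered on $\Gamma$, (6) gives

$$\mathcal H^n(\Sigma\cap\mathbf B_r\cap\{d<\rho\})\le C\rho r^{n-1}. \tag{7}$$

Hence $F=\mathbf f\,\mathcal H^{n-1}\llcorner\Gamma$ with $\mathbf f$ locally bounded. We must show that $\mathbf f=0$.

**Step 2: blow-up.** Near $K$ we have $D^2d=d^{-1}e_\theta\otimes e_\theta+O(1)$, where $e_\theta$ is the unit angular direction around $K$. Test the classical first variation with $Dd$ times cutoffs. By (7) the cutoff errors near $\Gamma$ stay bounded. Therefore

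$$\lambda=d^{-1}\big(1-(N\cdot e_\theta)^2\big)\,\mathcal H^n\llcorner\Sigma$$

is locally finite. As $\lambda(\Gamma)=0$, at $\mathcal H^{n-1}$-a.e. point of $\Gamma$ we have $\lambda(\mathbf B_r)=o(r^{n-1})$. Fix such a point $(0,z_0)$ that is also a Lebesgue point of $\mathbf f$.

Write $x=(x',y)\in\mathbb R^2\times\mathbb R^{n-2}$ with $T_0K=\{x'=0\}$, and let $\theta$ be the polar angle of $x'$. For $r_j\downarrow0$ put

$$u_j(x)=\frac{u(r_jx)-z_0}{r_j},\qquad w_j(x)=r_ju(r_jx)=r_jz_0+r_j^2u_j(x),\qquad T_j(x)=T(r_jx).$$

Then $\operatorname{div}T_j=-w_j$ and $|w_j|\le C_0/d_j$, where $d_j=d(r_j\cdot)/r_j\to|x'|$ locally uniformly.

By (7), a subsequence of the subgraphs $E_j$ of $u_j$ converges to a set $E_\infty$ of locally finite perimeter. By the choice of the point, $\int_{\partial E_j}(1-(N\cdot e_\theta)^2)\to0$ on bounded sets. So $\mathbf 1_{E_\infty}$ depends only on $\theta$, and $E_\infty$ is a finite union of sectors.

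Off the axis, the extended normals have locally bounded divergence. Hence there the $E_j$ minimize perimeter up to an error bounded by a constant times the volume of the perturbation. For such sets the perimeter measures converge, and limit points of $\partial E_j$ lie in $\partial E_\infty$ [Ma, Theorem 21.14]. Together with (7) and Reshetnyak's continuity theorem, this shows that $\partial E_j\to\partial E_\infty$ as varifolds. Consequently

$$\int_{\partial E_\infty}\operatorname{div}_{\partial E_\infty}Y=\mathbf f(0,z_0)\cdot\int_{\{x'=0\}}Y .$$

It suffices to show that $\partial E_\infty$ is empty or a hyperplane.

**Step 3: no sector has opening less than $\pi$.** Suppose otherwise. After a rotation, and possibly replacing $u$ by $-u$, there are $0<\alpha<\alpha'<\pi/2$ with the following property. For the subsets $S=\{|\theta|<\alpha\}$ and $S'=\{|\theta|<\alpha'\}$ of $\mathbb R^n$,

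$$u_j\to+\infty\ \text{ in }S,\qquad u_j\to-\infty\ \text{ in }\overline{S'}\setminus\overline S,$$

locally uniformly. In particular $\limsup w_j\le0$ locally uniformly on $\overline{S'}\setminus\overline S$.

Let $\zeta(y)$ be a standard cutoff, equal to $1$ for $|y|\le R$ and to $0$ for $|y|\ge2R$. If $n=2$, put $\zeta=1$. Let $h$ be a step with $h'$ supported in $[1,2]$. In what follows, $j$ is always chosen last.

*The functions $w_j$ are large on a definite part of $S$.* Since $\sin\alpha<1$, there are $a>0$ and $0\le\xi\in C_c^\infty(a,1)$ with $\sin\alpha\int x_1|\xi'|<\int\xi$. For instance, smooth the function $(1-x_1)_+$ and cut it off near $0$.

Let $\varphi\ge0$ be supported in $S'$ and equal $\xi(x_1)\zeta(2y)$ near $\overline S$. Testing the equation gives

$$\int\varphi\,h'(u_j)\,T_j\cdot Du_j=\int h(u_j)(w_j\varphi-T_j\cdot D\varphi).$$

By varifold convergence the left side tends to $\int_{\partial S}\varphi$. Hence, for large $R$,

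$$\liminf_j\int_Sw_j\varphi\ \ge\int_{\partial S}\varphi-\int_S|D\varphi|\ \ge cR^{n-2}.$$

On $Q=S'\cap\{a<x_1<1,\ |y|<R\}$ we have $|w_j|\le C$. So for some $s_0>0$ independent of $R$,

$$|Q\cap\{w_j>s_0\}|\ge cR^{n-2}. \tag{8}$$

*The forces at a low level cannot balance.* Let $0<s<s_0/2$ and put $a_j=h_s'(w_j)\sqrt{r_j^4+|Dw_j|^2}$. The rescaled form of (5) is

$$\int a_j\big(\operatorname{div}X-DX(T_j,T_j)\big)+r_j^4h_s''(w_j)\,T_j\cdot X=\int b_s(w_j)\operatorname{div}X .$$

Test $\operatorname{div}T_j=-w_j$ with $h_s(w_j)$ times a cutoff. This shows that $\int_Ba_j\le C$ for every ball $B$ of radius $a/8$ centered in $\{x_1\ge a/2\}$, with $C$ independent of $s$ and $R$.

Take $X=\chi(x_1)\zeta(y)e_1$, where $\chi=0$ for $x_1\le a/2$, $\chi'\ge0$, $\chi'=1$ on $[a,1]$, and $\chi'=0$ for $x_1\ge2$. We may integrate only over $S'\cap\{|x'|<2C_0/s\}$, because $w_j<s$ where the boundary of this region meets $\operatorname{spt}X$. Since $0\le b_s\le2s$, we obtain

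$$\int_Qa_j\big(1-(T_j\cdot e_1)^2\big)\le CsR^{n-2}+C_sR^{n-3}+o(1). \tag{9}$$

Consider a segment of $Q$ parallel to $e_2$ that meets $\{w_j>s_0\}$. On it, $h_s(w_j)$ takes both values $0$ and $1$. By (8),

$$\int_Qa_j|T_j\cdot e_2|=\int_Q|\partial_2h_s(w_j)|\ge cR^{n-2}.$$

Also $\int_Qa_j\le CR^{n-2}$. By Cauchy–Schwarz, the left side of (9) is at least $cR^{n-2}$, with $c$ independent of $s$ and $R$. Choosing $s$ small and then $R$ large gives a contradiction. ∎

## 4. A convex test function

**Lemma 7.** *Let $1\le k\le n$, $0<\varepsilon<1$, $\delta>0$ and $x_1,\dots,x_\ell\in\mathbb R^n$. There is a smooth function $v$ on $\mathbb R^n$ with*

$$0\le D^2v\le I,\qquad |D^3v|\le\frac C\delta,\qquad |Dv|\le \frac C\varepsilon\,\delta\,\ell^{1/k},$$

*and $\Delta v\ge n-k+1-\varepsilon$ on $\bigcup_iB_\delta(x_i)$. Here $C=C(n)$.*

*Proof.* By scaling, let $\delta=1$.

**Step 1.** Given $\ell$ points $y_i\in\mathbb R^k$, there is a smooth convex $\phi$ on $\mathbb R^k$ with $|D\phi|\le4\ell^{1/k}$ and $\Delta\phi\ge1$ on $\bigcup B_3(y_i)$.

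Indeed, Brenier's theorem [Br] gives a convex function whose gradient pushes Lebesgue measure on $O=\bigcup B_4(y_i)$ to Lebesgue measure on the centered ball of the same volume. It can be taken to be a supremum of affine functions with slopes in that ball. Its Alexandrov Hessian has determinant $1$ a.e. in $O$ [Mc]. So its distributional Laplacian is at least $k$ in $O$. Now mollify.

**Step 2.** Let $Y=(y_1,\dots,y_\ell)\in(\mathbb R^n)^\ell$. For each coordinate projection $\pi:\mathbb R^n\to\mathbb R^k$, let $\phi_\pi$ be the function of Step 1 for the points $\pi y_i$.

By the Cauchy–Binet formula, for each $k$-plane $V$ there is a $\pi$ such that all singular values of $\pi|_V$ are at least $\binom nk^{-1/2}$. Hence $\Phi_Y=C\varepsilon^{-1}\sum_\pi\phi_\pi\circ\pi$ is convex and satisfies

$$|D\Phi_Y|\le L:=C'\varepsilon^{-1}\ell^{1/k},\qquad \operatorname{tr}_VD^2\Phi_Y\ge kn/\varepsilon\quad\text{for all $k$-planes }V. \tag{10}$$

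The first bound holds everywhere and the second on $\bigcup B_3(y_i)$.

Cover the compact convex set $\mathcal Y=\prod_i\overline B_L(x_i)$ by finitely many sets $\{\max_i|y_i-y_i^a|<1\}$, and take a subordinate partition of unity $\chi_a$. Then $\Psi_Y=\sum_a\chi_a(Y)\Phi_{Y^a}$ is smooth and convex, and $D\Psi_Y$ depends continuously on $Y$ in the uniform norm. It satisfies (10), with the second bound on $\bigcup B_2(y_i)$.

**Step 3.** The map $p_Y=(\mathrm{id}+D\Psi_Y)^{-1}$ is smooth and $1$-Lipschitz. It depends continuously on $Y$ and moves points by at most $L$. By Brouwer's theorem there is $Y\in\mathcal Y$ with $p_Y(x_i)=y_i$ for all $i$.

Let $v_0(x)=\min_y\{\Psi_Y(y)+\frac12|x-y|^2\}$. Then

$$Dv_0=x-p_Y(x),\qquad D^2v_0=I-\big(I+D^2\Psi_Y(p_Y(x))\big)^{-1}.$$

So $|Dv_0|\le L$ and $0\le D^2v_0\le I$.

If $x\in B_2(x_i)$, then $p_Y(x)\in B_2(y_i)$. There, by (10), $D^2\Psi_Y$ has at least $n-k+1$ eigenvalues that are at least $n/\varepsilon$. Thus $\Delta v_0(x)\ge n-k+1-\varepsilon$. Mollifying $v_0$ at scale $1$ gives $v$. ∎

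## 5. Proof of Theorem 1

Assume (A′) or (B). Fix a step $h$ with $h'$ supported in $[1,2]$. Unless stated otherwise, constants depend only on $n$ and $h$. For $t\ge1$ put $g_t(s)=\int_0^sh_t$ and

$$G_t=g_t(u)\,dx+\sigma,\qquad M_t=h_t'(u)\,W\,T\otimes T,\qquad J_t=\operatorname{tr}M_t=h_t'(u)\,T\cdot Du .$$

The measures $G_t$ decrease in $t$ and are supported in $\overline{\{u>t\}}$. Since $g_t(s)\ge s-2t$, we have $u\mathbf 1_{\{u>t\}}dx\le2G_{t/4}$.

Note that $b_t=sh_t-g_t=-t\partial_tg_t$. So (S3) reads

$$\int J_t\varphi=G_t(\varphi)-t\partial_tG_t(\varphi)-\int h_t(u)\,T\cdot D\varphi . \tag{11}$$

Insert this identity, with $\varphi=\operatorname{div}X$, into (5), and use $h_t'(u)W=J_t+h_t'(u)\nu$. We get

$$G_t(\operatorname{div}X)-\int M_t:DX=\int h_t(u)T\cdot D\operatorname{div}X-h_t'(u)\nu\operatorname{div}X-h_t''(u)T\cdot X .$$

Therefore

$$\Big|G_t(\operatorname{div}X)-\int M_t:DX\Big|\le\frac Ct\|X\|_{C^2}\,G_{t/4}(\operatorname{spt}X). \tag{12}$$

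### 5.1. A differential inequality

**Lemma 8.** *If $t\ge2$, $x\in\overline{\{u>4t\}}$ and $B_{3/t}(x)\Subset\Omega$, then $G_t(B_{3/t}(x))\ge ct^{1-n}$.*

*Proof.* On $\{u\ge5t/2\}$ we have $g_t(u)\ge u/5$. So we are done if $u>3t$ on $B_{1/t}(x)\setminus K$.

Otherwise $u(x_1)=3t$ for some $x_1\in B_{1/t}(x)\setminus K$. This follows from continuity in case (A′), and from connectedness of $B_{1/t}(x)\setminus K$ in case (B).

By (S1), the monotonicity formula [Si, §17] applies in $\mathbf B_{1/t}(x_1,3t)$, where $|H|\le4t$. Hence $\int_DW\ge ct^{-n}$, where $D=B_{1/t}(x_1)\cap\{|u-3t|<1/t\}$.

Now use (S3) with a step that vanishes below $3t-2/t$ and has derivative at least $t/4$ on $[3t-1/t,3t+1/t]$. Test it with a cutoff supported in $B_{2/t}(x_1)$. As $W\le T\cdot Du+1$, this gives $t\int_DW\le CG_t(B_{3/t}(x))$. ∎

Until the end of Section 5.2, let $1\le k\le n-1$ and $m=n-1-k$.

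**Lemma 9.** *Let $B_{4r}\Subset\Omega$ with $r\le1$. Let $0\le\varphi\in C_c^\infty(B_{2r})$ satisfy $|D^i\varphi|\le\Lambda r^{-i}$ for $i\le2$. For $s\ge7/r$, $t\ge4s$ and $0<\varepsilon<1$,*

$$t\partial_tG_t(\varphi)+(m+1-\varepsilon)G_t(\varphi)\le C\Lambda\Big[\frac1\varepsilon\big(r^{-k}s^mG_s(B_{4r})\big)^{1/k}+\frac st\Big]G_{t/4}(B_{4r}).$$

*Proof.* We may take $\Lambda=1$. By Lemma 8, the set $\overline{\{u>4s\}}\cap B_{2r}$ is covered by $\ell\le Cs^{n-1}G_s(B_{4r})$ balls of radius $\delta=7/s$. This set contains $\operatorname{spt}G_t\cap B_{2r}$. Take $v$ from Lemma 7, so that

$$|Dv|\le\eta:=C\varepsilon^{-1}\big(s^mG_s(B_{4r})\big)^{1/k}.$$

Put $X=\varphi Dv$. Then $\|X\|_{C^2}\le C(s+\eta/r^2)$. On $\operatorname{spt}G_t$,

$$\operatorname{div}X\ge(m+2-\varepsilon)\varphi-\eta|D\varphi| .$$

Since $M_t\ge0$ and $D^2v\le I$,

$$M_t:DX\le J_t(\varphi+\eta|D\varphi|).$$

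By (S3), $\int_{B_{2r}}J_t\le CG_{t/4}(B_{4r})$. So (12) yields

$$(m+2-\varepsilon)G_t(\varphi)\le\int J_t\varphi+C\Big(\frac\eta r+\frac st\Big)G_{t/4}(B_{4r}).$$

Now apply (11), whose last term is at most $C(tr)^{-1}G_{t/4}(B_{4r})$. ∎

### 5.2. Descent in dimension

**Lemma 10.** *There are $\varepsilon_0>0$ and $\alpha\in(0,1]$ with the following property. If $R\le1$, $B_{2R}(x)\Subset\Omega$ and*

$$\limsup_{t\to\infty}t^mG_t(B_{2R}(x))<\varepsilon_0R^k,$$

*then $G_t(B_R(x))=O(t^{-m-\alpha})$.*

*Proof.* For $y\in B_R(x)$, $\rho\le R$ and $s\ge28/\rho$, let

$$e=e(y,\rho,s)=\sup_{t\ge s}\rho^{-k}t^mG_t(B_\rho(y)).$$

Apply Lemma 9 with $r=\rho/4$, $\varepsilon=1/2$, and a standard cutoff $\varphi$ equal to $1$ on $B_r(y)$. The function $\Theta(t)=\rho^{-k}t^mG_t(\varphi)$ satisfies

$$t\Theta'+\tfrac12\Theta\le C(e^{1/k}+s/t)\,e\qquad(t\ge4s).$$

Integrating gives $\Theta(t)\le C(e^{1/k}+(s/t)^{1/2})\,e$. So we can fix $\lambda\ge4$ large and $\varepsilon_0$ small such that

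$$e(y,\rho,s)\le\varepsilon_0\quad\Longrightarrow\quad e(y,\rho/4,\lambda s)\le4^{-n-1}e(y,\rho,s).$$

By hypothesis, there is one large $s$ with $e(y,R,s)\le\varepsilon_0$ for all $y\in B_R(x)$. Iterate $j$ times, and cover $B_R(x)$ by $C4^{jn}$ balls of radius $4^{-j}R$. We get $t^mG_t(B_R(x))\le C4^{-j}$ for $t\ge\lambda^js$. Take $\alpha=\log4/\log\lambda$. ∎

**Lemma 11.** *If $t^mG_t\to0$ on compact subsets of an open set $U\subset\Omega$, then $t^{m+1}G_t$ converges weakly to a Radon measure on $U$.*

*Proof.* By Lemma 10, $G_t=O(t^{-m-\alpha})$ on compact subsets of $U$. Put $\beta=\alpha/(4k)$. Apply Lemma 9 in any ball $B_{4r}\Subset U$ with $r\le 1$, taking $s=\sqrt t$ and $\varepsilon=t^{-\beta}$. For large $t$,

$$\frac d{dt}\big(t^{m+1}G_t(\varphi)\big)\le C_{u,\varphi,r}\,t^{m-\beta}\,G_{t/4}(B_{4r}). \tag{13}$$

Suppose $G_t=O(t^{-a})$ locally in $U$, with $a+\beta<m+1$. Then (13) improves this to $O(t^{-a-\beta})$. After finitely many such steps, decreasing $a$ slightly to avoid equality, we reach $a+\beta>m+1$. The right side of (13) is then integrable.

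A nonnegative function whose derivative is bounded above by an integrable function has a finite limit. So $t^{m+1}G_t(\varphi)$ converges, and a partition of unity finishes the proof. ∎

Since $u\in L^1_{\rm loc}$, we have $G_t\to\tilde\mu_{n-1}:=\sigma$ on $\Omega_{n-1}:=\Omega$. Lemma 11 now defines, for $k=n-1,\dots,0$ in turn,

$$\tilde\mu_k=\lim_{t\to\infty}t^{\,n-1-k}G_t\ \text{ on }\Omega_k,\qquad P_k=\operatorname{spt}\tilde\mu_k\subset P,\qquad\Omega_{k-1}=\Omega_k\setminus P_k .$$

By Lemma 8, each point of $P\cap\Omega_0$ is an atom of $\tilde\mu_0$ of mass at least $c$. Hence $P\cap\Omega_0=P_0$ is locally finite in $\Omega_0$, and $P=\bigcup P_k$.

Lemma 8 also shows that each compact subset of $P\cap\Omega_k$ is covered by $O(t^k)$ balls of radius $7/t$. This is the Minkowski bound.

### 5.3. Stationarity

Let $k\ge1$ and $m=n-1-k$. Put $\overline M_\tau=\int_\tau^{e\tau}t^mM_t\,\frac{dt}t$. By (11),

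$$t^m\int J_t\varphi=(m+1)\,t^mG_t(\varphi)-t\partial_t\big(t^mG_t(\varphi)\big)+o(1)$$

for $\varphi\in C_c^\infty(\Omega_k)$. Thus $\operatorname{tr}\overline M_\tau\to(n-k)\tilde\mu_k$.

Along a sequence, $\overline M_\tau\to Q\tilde\mu_k$, where $Q\ge0$ is symmetric with trace $n-k$. Put $\Pi=I-Q$. By (12),

$$\Pi\le I,\qquad\operatorname{tr}\Pi=k,\qquad\int\Pi:DX\,d\tilde\mu_k=0\quad\text{for all }X\in C_c^\infty(\Omega_k;\mathbb R^n).$$

We now argue as in [AS]. Take $X=\gamma(|x-p|/r)(x-p)$ with $\gamma$ a nonincreasing cutoff. The first two properties of $\Pi$ show that $r^{-k}\tilde\mu_k(B_r(p))$ is nondecreasing in $r$. So the $k$-density exists and is finite. By Lemma 10 it is at least $c>0$ at every $p\in P_k$.

By Preiss's theorem [Pr], a measure with positive finite $k$-density almost everywhere is $k$-rectifiable. Blow up at a Lebesgue point $p$ of $\Pi$ with tangent plane $V$. Then $\int_V\Pi(p):DX=0$ for all $X$, so $\Pi(p)$ annihilates $V^\perp$. As $\Pi\le I$ and $\operatorname{tr}\Pi=k$, $\Pi(p)$ is the orthogonal projection onto $V$.

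Thus $\tilde\mu_k$ is the weight of a stationary rectifiable varifold. Since its density is bounded below, a relatively open dense subset of its support is a smooth minimal submanifold [Al, §8].

### 5.4. Conclusion

**There is no stratum of dimension $n-1$.** If $\sigma\ne0$, we are in case (A′), and $u=+\infty$ on a piece of smooth hypersurface. In a small ball divided by this hypersurface, redefine $u=+\infty$ on one side. The new function satisfies (A′), and its singular set is a proper subset of the ball with positive measure. This contradicts Proposition 6. Hence $\sigma=0$ and $\Omega_{n-2}=\Omega$.

**The limits $\mu_k$.** Let $k\le n-2$, $m=n-1-k$, $0\le\varphi\in C_c(\Omega_k)$ and $V(s)=\int_{\{u>s\}}\varphi$. Then $G_t(\varphi)=\int h(s/t)V(s)\,ds$. If $h'$ is supported in $[1,\kappa]$ with $1<\kappa\le2$, then

$$G_t(\varphi)\le\int_t^\infty V\le G_{t/\kappa}(\varphi).$$

By induction, the sets $\Omega_k$ therefore do not depend on $h$. Letting $\kappa\downarrow1$ shows that $t^m\int_t^\infty V$ converges. Since $V$ is monotone, $t^{m+1}V(t)$ converges too. So $\mu_k$ exists, and $\tilde\mu_k=\mu_k\int_1^\infty h(s)s^{-m-1}ds$. This proves Theorem 1 under (A′) or (B).

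**(A) implies (A′).** Let $p\in\Omega\cap\partial K$. In a small ball $B$ about $p$ we have $|u|>1$ off $K$. So $|u|$ is a solution satisfying (A′) in $B$, and hence $\mathcal H^{n-1}(K\cap B)=0$.

It follows that the interior of $K$ has no boundary point in $\Omega$, so it is empty. Moreover $B\setminus K$ is connected, so $u$ has one sign there. Thus (A′) holds. ∎

**Proof of Corollary 2.** (a) Here $K$ is the union of the pole sets of $u$ and $-u$. If $n=2$, only $P_0$ occurs. If $K$ is compact, let $k$ be the largest index with $P_k\neq\emptyset$. Then $\Omega_k=\Omega$ and $P_k$ is compact. If $k\ge1$, testing stationarity with $X=x$ near $P_k$ gives $k\mu_k(\Omega)=0$, a contradiction. So $K$ is discrete, and [DLLM] gives (2).

(b) For $j>k$ we have $\mathcal H^j(K)=0$, so $\mu_j=0$. By the constancy theorem [Si, §41], $\mu_k$ is a constant multiple of $\mathcal H^k\llcorner K$. If the constant is positive for $u$ or for $-u$, the first alternative holds. Otherwise $\Omega_{k-1}=\Omega$ for both signs, and the second holds. ∎

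## 6. Proof of Theorem 3

Put $m=n-k-1$. Near the given point, write $K=\{(y,c_0(y))\}$ with $y$ near $0\in\mathbb R^k$. We use variables $(\epsilon,y,\theta)$ with $\theta\in S^m$. In Steps 1 and 2, "smooth" means smooth up to $\epsilon=0$, and $O(\epsilon^j)$ denotes $\epsilon^j$ times a smooth function.

**Step 1: an approximate solution.** This step adapts the iteration of [MMP]. Let $c(\epsilon,y)$ and $w(\epsilon,y,\theta)$ be smooth, with $c(0,\cdot)=c_0$. Let $\vec H$ and $\mathrm{II}$ be the mean curvature vector and second fundamental form of the graph of $c(\epsilon,\cdot)$. Choose an orthonormal normal frame $e_a$ of this graph as a smooth function of $D_yc$, and put $\omega=\sum\theta_ae_a$. Consider the hypersurface

$$\Sigma_0:\qquad x=(y,c)+(\epsilon+\epsilon^3w)\,\omega,\qquad z=m/\epsilon,$$

with the normal pointing away from $K\times\mathbb R$.

The vectors $\partial_yx$ and $\epsilon^{-1}\partial_\theta x$ are smooth and independent. So the normal of a horizontal slice is smooth, and so is $\epsilon H_\Gamma$, where $H_\Gamma$ is the mean curvature of the slice.

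For $w=0$ the slice is a tube. Its principal curvatures are $1/\epsilon$ ($m$ times) and $-\kappa_i/(1-\epsilon\kappa_i)$, where the $\kappa_i$ are the eigenvalues of $\mathrm{II}\cdot\omega$. Linearizing in the normal displacement $\epsilon^3w$ gives

$$H_\Gamma=\frac m\epsilon-\vec H\cdot\omega-\epsilon\big(|\mathrm{II}\cdot\omega|^2+(\Delta_\theta+m)w\big)+\epsilon^2R_1 .$$

Here $R_1$ is a smooth function of $\epsilon$, $\theta$ and finitely many $(y,\theta)$-derivatives of $c$ and $w$.

Let $V$ be the normal velocity of the slices with respect to $z$, and $\dot V$ its derivative along normal trajectories. The mean curvature of $\Sigma_0$ is

$$H=H_\Gamma(1+V^2)^{-1/2}-\dot V(1+V^2)^{-3/2}.$$

Since $\partial_z=-m^{-1}\epsilon^2\partial_\epsilon$, we have $\partial_zx=O(\epsilon^2)$, $V=O(\epsilon^2)$ and $\dot V=O(\epsilon^3)$. Thus $H=H_\Gamma+\epsilon^3R_2$. Here $R_2$ is a smooth function of $\epsilon$, $\theta$ and finitely many derivatives of $c$ and $\epsilon^2w$, each of order at most two in $\epsilon$.

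Suppose $H-z=\epsilon^jf(y,\theta)+O(\epsilon^{j+1})$ with $j\ge1$. Since $K$ is minimal, this holds with $j=1$ for $c=c_0$ and $w=0$. Replacing $(c,w)$ by $(c+\epsilon^jc_j(y),\,w+\epsilon^{j-1}w_j(y,\theta))$ changes $f$ to

$$f-\theta\cdot\mathcal Jc_j-(\Delta_\theta+m)w_j .$$

Here $\mathcal J$ is the linearization at $c_0$ of $c\mapsto(\vec H\cdot e_a)_a$. Its principal part is an invertible matrix times a scalar elliptic operator, so it is locally solvable.

The operator $\Delta_\theta+m$ is invertible on the orthogonal complement of the linear functions of $\theta$. We can therefore remove the linear part of $f$ with $c_j$ and the rest with $w_j$. For $j=1$, $f$ is even in $\theta$, so we take $c_1=0$. After finitely many steps,

$$c=c_0+O(\epsilon^2),\qquad H-z=O(\epsilon^{n+7}).$$

**Step 2: a right inverse.** On the normal graph of a function $v$ over $\Sigma_0$, the quantity $H-z$ becomes

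$$(H-z)|_{\Sigma_0}-Lv+Q(v),\qquad L=\Delta_{\Sigma_0}+|A|^2+\nu,$$

where $Q$ vanishes to second order. Put $a=n+5$ and $\mathcal U=\{z>1/\delta,\ |y|<\delta\}$. We claim that for small $\delta$,

$$\|z^{-a}\psi\|_{L^2(\Sigma_0)}\le C\|z^{-a}L\psi\|_{L^2(\Sigma_0)}\qquad\text{for all }\psi\in C_c^\infty(\mathcal U). \tag{14}$$

Up to $O(\epsilon^2)$, the frame $(\partial_z,\partial_y,\epsilon^{-1}\partial_\theta)$ agrees with that of the vertical cylinder over the $\epsilon$-tube about $K$. Let $g_{ij}(y)$ be the metric of $K$. Then $|A|^2=m\epsilon^{-2}+O(1)$. By minimality, the area element is $\epsilon^m(\sqrt{\det g}+O(\epsilon^2))\,dz\,dy\,d\theta$. With $D'=(\partial_z,\epsilon^{-1}\nabla_\theta)$,

$$\begin{aligned}|\nabla\psi|^2={}&|D'\psi|^2+g^{ij}\psi_{y_i}\psi_{y_j}+O(\epsilon)[D_y\psi,D_y\psi]\\&+O(\epsilon)[D_y\psi,D'\psi]+O(\epsilon^2)[D'\psi,D'\psi],\end{aligned} \tag{15}$$

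where the brackets denote bilinear forms.

Let $\|\cdot\|$ be the $L^2$ norm for $dz\,dy\,d\theta$. Let $L_0$ be the operator, symmetric for this measure, defined by $-\int\psi L_0\psi=\int|\nabla\psi|^2-m\epsilon^{-2}\psi^2$. The expansions above give

$$z^{-a-m/2}\,L\,z^{a+m/2}=L_0+L_1,\qquad|L_1\psi|\le C\big(|\psi|+|D_y\psi|+\epsilon|\nabla\psi|\big).$$

Multiplying $L_0\psi$ by $\epsilon^2\psi$ and integrating gives

$$\|\epsilon\nabla\psi\|^2\le C\|\psi\|\big(\|\psi\|+\|L_0\psi\|\big).$$

Next multiply $-L_0\psi$ by $y\cdot D_y\psi+\frac k2\psi$. The potential $m\epsilon^{-2}$ drops out, because it is independent of $y$. If $\mathsf g^{-1}$ denotes the form (15), the integral equals

$$\int\mathsf g^{-1}(d\psi,d_y\psi)-\tfrac12(y\cdot D_y\mathsf g^{-1})(d\psi,d\psi)\ \ge\ c\|D_y\psi\|^2-C\|\epsilon\nabla\psi\|^2 .$$

Combine these two estimates with the Poincaré inequality $\|\psi\|\le2\delta\|D_y\psi\|$. For small $\delta$ we obtain

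$$\|\psi\|+\|D_y\psi\|+\|\epsilon\nabla\psi\|\le C\delta\|L_0\psi\| .$$

So $L_1$ can be absorbed, which proves (14). Fix such a $\delta$.

By (14), the symmetry of $L$ and the Riesz representation theorem, there is a linear map $\mathcal R$ with

$$L\mathcal Rf=f\ \text{ in }\mathcal U,\qquad\|z^a\mathcal Rf\|_{L^2}\le C\|z^af\|_{L^2}.$$

**Step 3: the exact solution.** The surface $\Sigma_0$ has bounded geometry at scale $1/z$. Let $\|v\|_{j,b}$ be the supremum of $z^b$ times the scale-invariant $C^{j,1/2}$ norm of $v$ on balls of radius $c/z$.

For $z_1$ large, let $\chi$ be a standard cutoff supported in $\{z>z_1,\ |y|<3\delta/4\}$ and equal to $1$ on $\{z>z_1+1,\ |y|<\delta/2\}$. Put $b=a-n/2$, so that $2b-3=a+2$.

Since $\|z^af\|_{L^2}\le C\|f\|_{0,a+1}$, interior elliptic estimates give $\|\mathcal Rf\|_{2,b}\le C\|f\|_{0,a+1}$ on $\operatorname{spt}\chi$. By scaling, for $v$ and $v'$ in a bounded set,

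$$\|Q(v)-Q(v')\|_{0,2b-3}\le C\big(\|v\|_{2,b}+\|v'\|_{2,b}\big)\|v-v'\|_{2,b}.$$

Hence, on the unit ball of $\|\cdot\|_{0,a+1}$, the map

$$f\mapsto\chi\big((H-z)|_{\Sigma_0}+Q(\mathcal Rf)\big)$$

has size and Lipschitz constant $O(1/z_1)$. So it has a fixed point $f$. The normal graph of $v=\mathcal Rf$ satisfies $H=z$ where $\chi=1$. Moreover $|v|+z^{-1}|\nabla v|\le Cz^{-6}$.

**Step 4: it is a graph.** Put $\xi=\epsilon\theta\in\mathbb R^{m+1}$. The horizontal projection of this hypersurface has the form

$$x=(y,c_0(y))+\sum_a\xi_a\,e_a(Dc_0(y))+R(y,\xi),\qquad|R|\le C|\xi|^2,\quad|DR|\le C|\xi| .$$

It extends to a $C^1$ diffeomorphism near $(y,\xi)=0$ that maps $\{\xi=0\}$ onto a piece of $K$. Also $d=|\xi|+O(|\xi|^2)$.

So the hypersurface is the graph of a $C^2$ function $u=m/d+O(1)$ over $\Omega\setminus K$, for a small neighborhood $\Omega$. The chosen normal points upward, because $u$ decreases away from $K$. Hence $u$ solves (1). ∎

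## 7. Proof of Theorem 5

Write $x=(x_1,x')$ with $x'\in\mathbb R^{n-1}$. By the Cauchy–Kovalevskaya theorem there is an analytic function $\gamma(x',z)$ near the origin with

$$\operatorname{div}\frac{D\gamma}{\sqrt{1+|D\gamma|^2}}=z,\qquad\gamma(x',0)=0,\qquad\gamma_z(x',0)=\frac{|x'|^2}{2n}.$$

Its Taylor series has no terms of degree at most two. Its cubic part has Laplacian $z$ and the same Cauchy data. Hence

$$\gamma=\frac{z|x'|^2}{2n}+\frac{z^3}{6n}+O(|(x',z)|^4),\qquad\gamma_z=\frac{|x'|^2+z^2}{2n}+O(|(x',z)|^3).$$

Thus $\gamma_z>0$ in a punctured neighborhood of the origin. The map $(x',z)\mapsto(\gamma(x',z),x')$ is therefore a homeomorphism between neighborhoods of the origin, and an analytic diffeomorphism off the origin.

Define $u$ by $x_1=\gamma(x',u(x))$. It is continuous, and analytic for $x\ne0$. The upward normal of its graph is $(-1,D\gamma)/\sqrt{1+|D\gamma|^2}$, whose divergence is $z$. So $u$ solves (1) for $x\ne0$. Finally $u(x_1,0)\sim(6nx_1)^{1/3}$, so $u$ is not Lipschitz at $0$. ∎
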